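\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\big\langle #1\big\rangle}

\title{Roughness of tilted interfaces in the 3D Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

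\vspace{-0.8cm}
\begin{abstract}
We study the interface between the two phases of the Ising model on $\Z^3$. Dobrushin (1972) showed that an interface parallel to a coordinate plane is rigid at low temperatures. A tilted interface is instead predicted to be rough at every subcritical temperature, with squared height fluctuations of order $\log L$ in a box of side $L$. In two dimensions, the fluctuations of the diagonal interface drive the recent proof of polynomial mixing with plus boundary conditions. In three dimensions, to our knowledge, no interface had been shown to be rough at any positive temperature.

We prove a lower bound of the predicted order for generic tilts, at all $\beta>\beta_c$. For all slopes outside a set of arbitrarily small measure, and under every boundary condition, the mean squared displacement of the interface from any plane of that slope is at least $c\log L$. Hence, for almost every slope, there is no Gibbs state with bounded mean squared displacement, and Glauber dynamics roughens an initially flat interface.

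The proof uses no expansion and no planarity. We place the interface in a weak gravitational field and bound its stiffness by averaging a concave free energy over the slope. We then show that each time the field is weakened by a constant factor, the squared width grows by a constant.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The Ising model on a finite set $\Lambda\subset\Z^3$, at inverse temperature $\beta$ and with boundary condition $\eta\in\{\pm1\}^{\Lambda^c}$, is the distribution
\begin{equation}\label{eq:ising}
 \pi_\Lambda^\eta(\sigma)\propto\exp\Big(\beta\sum_{u\sim v}\sigma_u\sigma_v\Big)\,,
\end{equation}
where the sum is over edges meeting $\Lambda$ and $\sigma=\eta$ off $\Lambda$. For $\beta>\beta_c$, the all-plus and all-minus boundary conditions produce distinct infinite-volume phases $\pi^+$ and $\pi^-$, with magnetizations $\pm m$, where $m=m(\beta)>0$.

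In this regime, convergence to equilibrium is governed by the interfaces between the phases. Lifshitz~\cite{Lifshitz} predicted that a droplet of one phase inside the other shrinks by curvature and disappears in polynomial time. Ganguly and Gheissari~\cite{GG} recently proved the corresponding polynomial bound on the mixing time of Glauber dynamics on a square with plus boundary conditions. They pass to a box whose interface runs along the diagonal, and couple two copies of it one scale at a time. The coupling succeeds because the diagonal interface \emph{fluctuates}: on a segment of length $n$ it spreads over $\sqrt n$ heights, so two copies have a good chance to meet. For the Ising model on $\Z^3$, this approach meets an obstacle that is already static. It has not been known whether any interface fluctuates on a diverging scale.

That question is a classical one. In two dimensions every interface delocalizes, and all Gibbs states are translation invariant~\cite{Aizenman,Higuchi}. In three dimensions, Dobrushin~\cite{Dobrushin} proved that the horizontal interface stays within $O(1)$ of a plane when $\beta$ is large, which gives Gibbs states that are not translation invariant. A short proof, valid for all $\beta$ above the planar critical point, was found by van Beijeren~\cite{vB}, and the rigid interface is now understood in great detail~\cite{GL}. An interface that is not parallel to a coordinate plane should behave differently. It is expected to resemble a Gaussian free field at every $\beta>\beta_c$, and so to have squared fluctuations of order $\log L$; see~\cite{BGV,GL}.

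The rigorous results concern simplified models. At zero temperature the tilted interface is a lozenge tiling, and its fluctuations can be computed~\cite{CK,KOS}. For integer-valued height functions, Fr\"ohlich and Spencer~\cite{FS} proved roughness at high temperature, and Ott and Schweiger~\cite{OS} treated arbitrary tilts in that regime. Sheffield~\cite{Sheffield} showed that height functions with convex interactions delocalize at non-integer slopes, by a planar argument that gives no rate. Laslier and Lubetzky~\cite{LL} obtained the free field limit for a tilted low-temperature solid-on-solid model with an added potential.

We measure the position of the interface through the magnetization profile, which is meaningful all the way to $\beta_c$. Write sites as $v=(x,z)\in\Z^2\times\Z$ and put $B_L=\{-L,\dots,L\}^2$. For a plane $P(x)=s\cdot x+r$, let $\zeta_P(v)=z-P(x)$ be the height of $v$ above it, and let
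\[
 \Lambda_L(P)=\{v:\ x\in B_{2L},\ |\zeta_P(v)|\le L\}\,.
\]
By lattice symmetry, the slopes $s\in[-1,1]^2$ account for all directions.

\begin{definition}\label{def:width}
The \emph{deficit} of a measure $\mu$ at $v$ is $d_\mu(v)=m-\sgn(\zeta_P(v))\,\mu(\sigma_v)$. Its \emph{mean squared displacement} from $P$ at scale $L$ is
\[
 W_L(\mu,P)=\frac1{|B_L|}\sum_{x\in B_L}\ \sum_{z:\,|\zeta_P(v)|\le L^{1/4}}|\zeta_P(v)|\,d_\mu(v)\,.
\]
Let $W_L(s)$ be the infimum of $W_L(\pi^\eta_{\Lambda_L(P)},P)$ over all planes $P$ of slope $s$ and all boundary conditions $\eta$.
\end{definition}

To explain the name, suppose $\mu$ has the plus phase above a random surface $\phi$ and the minus phase below it. Then $d_\mu(v)$ is $2m$ times the probability that $v$ lies between $\phi$ and $P$. The inner sum is then about $m\,\mu[(\phi(x)-P(x))^2]$, truncated at height $L^{1/4}$. For large $\beta$, Dobrushin's theorem implies that $W_L(0)$ is bounded. Our main result is that a generic slope is rough.

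\begin{theorem}\label{thm:main}
Fix $\beta>\beta_c$. For every $\eps>0$ there exist $c>0$ and $L_0$ such that, for each $L\ge L_0$, there is a set $E_L\subset[-1,1]^2$ of Lebesgue measure at most $\eps$ with
\begin{equation}\label{eq:main}
 W_L(s)\ge c\log L\qquad\text{for all } s\in[-1,1]^2\setminus E_L\,.
\end{equation}
Moreover, $W_L(s)\to\infty$ as $L\to\infty$ for almost every $s\in[-1,1]^2$.
\end{theorem}

We give three consequences. The first is about Dobrushin boundary conditions $\eta^P$, which are plus where $\zeta_P>0$ and minus elsewhere. Let $\mathcal C^\pm$ be the set of sites joined to the $\pm$ part of the boundary by a path of $\pm$ spins. Let $\hgt(x)$ be the largest $|\zeta_P(v)|$ over the sites $v$ of column $x$ that lie in $\mathcal C^-$ above the plane or in $\mathcal C^+$ below it, and $0$ if there are none. At low temperatures this is the usual height of the interface in column $x$.

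\begin{corollary}\label{cor:dobrushin}
Fix $\beta>\beta_c$. For every plane $P$ of slope $s\in[-1,1]^2$ and every finite $\Lambda\supset\Lambda_L(P)$,
\[
 \frac1{|B_L|}\sum_{x\in B_L}\pi_\Lambda^{\eta^P}\big[(\hgt(x)+1)^2\big]\ge \tfrac12W_L(s)\,.
\]
In particular the left side is at least $\frac c2\log L$ for $s\notin E_L$.
\end{corollary}

The second is that Dobrushin's states have no analogue at a generic slope.

\begin{corollary}\label{cor:gibbs}
Fix $\beta>\beta_c$. For almost every $s\in[-1,1]^2$, every plane $P$ of slope $s$ and every Gibbs measure $\mu$ on $\Z^3$ satisfy $W_L(\mu,P)\to\infty$. In particular, no Gibbs measure has $d_\mu(v)\le C(1+|\zeta_P(v)|)^{-2-\delta}$ for all $v$, for any $C,\delta>0$.
\end{corollary}

The third concerns the continuous-time heat-bath Glauber dynamics on $\Z^3$. Start it from a flat interface, with a sample of $\pi^+$ on $\{\zeta_P>0\}$ and an independent sample of $\pi^-$ elsewhere. Let $\mu_t$ be its law at time $t$. Monotonicity gives $d_{\mu_t}\ge0$. Put
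\[
 V(t)=\limsup_{R\to\infty}\frac1{|B_R|}\sum_{x\in B_R}\sum_{z\in\Z}|\zeta_P(v)|\,d_{\mu_t}(v)\,,\qquad\text{so that } V(0)=0\,.
\]

\begin{corollary}\label{cor:glauber}
Fix $\beta>\beta_c$. For almost every $s\in[-1,1]^2$ and every plane of slope $s$, we have $\frac1t\int_0^tV(u)\,du\to\infty$ as $t\to\infty$.
\end{corollary}

These results have definite limits. We cannot name a slope at which they hold, so the diagonal slope $(1,1)$ remains open. We bound the displacement from planes, averaged over columns, and not the variance in a single column. We prove no matching upper bound on the displacement, and we do not obtain a mixing time bound in three dimensions.

\subsection{Challenges and ideas}

For a real-valued surface, roughness follows from a Mermin--Wagner argument. One adds a slowly varying function to the heights and checks that this costs little. On the lattice, heights move only in whole units, and raising a region by one unit creates a step whose cost is proportional to its length. This is exactly why the horizontal interface is rigid, so a proof of roughness has to use the tilt.

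The known ways of using the tilt rely on structure that the Ising interface lacks. Exact formulas are lost at positive temperature. Sheffield's argument needs the surface to be a graph, so that its level sets are planar and cannot cross one another, and overhangs destroy this. There is also no convergent expansion around the zero-temperature tiling, whose correlations decay only polynomially.

We never construct a deformation of the interface. We use instead that the free energy is a convex function of the slope, so that its second derivative, the \emph{stiffness}, is bounded for most slopes. For an interface held in place by a weak field, the stiffness controls the second moment of the spin covariance. This gives fluctuations of order one at a single scale, set by the field.

The remaining difficulty is to add the scales up, since different scales come from different measures. We do this by following the measure as the field varies. Block magnetizations are spread out at one field strength and concentrated at a somewhat larger one. The measure must therefore move at a definite speed, in the sense of Fisher information. That Fisher information is precisely the derivative of the squared width.

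Several ingredients have precedents. The identities of Section~\ref{sec:slab-fluct} are lattice forms of the sum rules for a fluid interface in gravity, due to Wertheim~\cite{Wertheim} and to Triezenberg and Zwanzig~\cite{TZ}. The concavity that we use is that of the Lov\'asz extension~\cite{Lovasz,Murota}. Combining lattice operations with vertical shifts is central to~\cite{Sheffield}. Bounding a susceptibility by integrating it over a parameter is in the spirit of Aizenman and Wehr~\cite{AW}. The variance comparison~\eqref{eq:newman} is Newman's~\cite{Newman}.

\section{Proof sketch}\label{sec:sketch}

Sections~\ref{sec:sketch-slab}--\ref{sec:sketch-scales} are informal, and treat the interface as a function $\phi$ on $B=B_L$, measured from the plane.

\subsection{An interface in weak gravity}\label{sec:sketch-slab}

We confine the model to a slab around the plane, and add a magnetic field that is roughly $g$ times the height above the plane. This penalizes the interface by $gm\sum_x\phi(x)^2$. Raising the field by one lattice unit has the same effect as raising the whole configuration. After averaging over the offset of the plane, this gives the sum rule
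\begin{equation}\label{eq:sketch-ward}
 \sum_y\Cov(\phi(x),\phi(y))\asymp1/g\,.
\end{equation}
This holds for rigid interfaces too. For them the sum comes from the rare offsets at which the entire interface hesitates between two layers.

\subsection{Averaging over the slope}\label{sec:sketch-slope}

Give each column its own offset. The logarithm of the partition function is supermodular in these offsets, and its average over a common shift is concave. Its second derivative under a tilt is at least a constant times $g^2\sum_{x,y}|x-y|^2\Cov(\phi(x),\phi(y))$. A tilt of order one changes the logarithm by only $O(|B|)$. So for most slopes,
\begin{equation}\label{eq:sketch-stiff}
 \sum_y|x-y|^2\Cov(\phi(x),\phi(y))\lesssim1/g^2\,.
\end{equation}
This is the step that fails for the horizontal interface. By~\eqref{eq:sketch-ward} and~\eqref{eq:sketch-stiff}, most of the covariance lives at distances $R\lesssim g^{-1/2}$. The average of $\phi$ over a block of side $R\asymp g^{-1/2}$ then has variance about $1/(gR^2)\asymp1$. It is here that we use that the interface is two-dimensional.

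\subsection{From one scale to many}\label{sec:sketch-scales}

Keep the blocks fixed and multiply $g$ by a large constant $\rho$. By~\eqref{eq:sketch-ward} the block averages become concentrated. The sum of their absolute fluctuations, weighted by area, therefore drops by order $|B|$. The FKG inequality bounds the variance of this sum by $O(|B|/g)$. Its derivative in $g$ is its covariance with the gravitational energy $Q\approx\text{const}-m\sum_x\phi(x)^2$, so Cauchy--Schwarz gives
\[
 \int_g^{\rho g}\Var_t(Q)\,dt\gtrsim|B|\,.
\]
The left side equals the increase in the mean of $Q$. Each factor $\rho$ in $g$ thus changes the squared width by a constant, and there is room for order $\log L$ such factors.

Finally, suppose some boundary condition gave a narrow interface. That measure could be fitted into the slab at a small cost in relative entropy. The Gibbs variational principle would then make the slab model narrow for all $g$ in our range, which is a contradiction.

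\subsection{Deducing the remaining statements from the logarithmic bound}\label{sec:deductions}

Before proving~\eqref{eq:main}, we derive everything else from it. We use two facts. First, $W_L(\mu,P)$ is affine in $\mu$, so $W_L(\mu,P)\ge W_L(s)$ whenever $\mu$ is a mixture of measures $\pi^\eta_{\Lambda_L(P)}$. Second, for such $\mu$, Lemma~\ref{lem:pure} below gives
\begin{equation}\label{eq:deficit-positive}
 d_\mu(v)\ge-Ce^{-cL}\qquad\text{if } x\in B_L \text{ and } |\zeta_P(v)|\le L^{1/4}\,.
\end{equation}

\begin{proof}[Proof of the last assertion of Theorem~\ref{thm:main}]
For $L'\ge10L$, cover at least half of $B_{L'}$ by disjoint translates of $B_L$ contained in it. Apply the first fact in each translate and~\eqref{eq:deficit-positive} to the remaining terms. This gives $\liminf_{L'\to\infty}W_{L'}(s)\ge\frac12W_L(s)$ for every $L$ with $W_L(s)\ge0$. By Fatou's lemma, the set of slopes lying in $E_L$ for all large $L$ has measure at most $\eps$. Every other slope has $\sup_LW_L(s)=\infty$, and hence $W_{L'}(s)\to\infty$. Since $\eps$ is arbitrary, the claim follows.
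\end{proof}

Corollary~\ref{cor:gibbs} is now immediate from the first fact.

\begin{proof}[Proof of Corollary~\ref{cor:dobrushin}]
Let $\mu=\pi_\Lambda^{\eta^P}$ and let $v$ lie above the plane. Given $\mathcal C^-$, the rest of $\Lambda$ has plus boundary conditions, so each of its spins has mean at least $m$. Hence
\[
 d_\mu(v)\le2\mu(v\in\mathcal C^-)\le2\mu\big(\hgt(x)\ge|\zeta_P(v)|\big)\,.
\]
The symmetric argument gives the same final bound below the plane. Summing over a column gives $\sum_z|\zeta_P(v)|\,d_\mu(v)\le2\mu[(\hgt(x)+1)^2]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:glauber}]
Fix $L$ and $t$, and let $R$ be much larger. Run the dynamics in $\Lambda_R(P)$ with boundary condition $\eta^P$, from the same initial spins. Let $\pi$ be its stationary law, $\mathcal E$ its Dirichlet form, and $f_u$ its density at time $u$. We have $f_0\le e^{CR^2}$, because $f_0\pi$ differs from $\pi$ only through the interactions across $O(R^2)$ edges. Dissipation of relative entropy gives
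\[
 \int_0^t\mathcal E(\sqrt{f_u},\sqrt{f_u})\,du\le CR^2\,.
\]
For $y\in B_R$, let $V_y=\{v:x\in y+B_{2L},\,|\zeta_P(v)|\le L\}$, and let $\mathcal E_y$ be the part of $\mathcal E$ that updates $V_y$. The conditional measures in $V_y$ satisfy a Poincar\'e inequality with a constant depending only on $L$ and $\beta$. With Cauchy--Schwarz, this gives
\[
 \big\|f_u-\pi(f_u\mid\sigma_{V_y^c})\big\|_{L^1(\pi)}\le C_L\,\mathcal E_y(\sqrt{f_u},\sqrt{f_u})^{1/2}\,.
\]
The average of the right side over $y\in B_R$ and $u\in[0,t]$ is at most $C_L't^{-1/2}$. The measure with density $\pi(f_u\mid\sigma_{V_y^c})$ is a mixture of Ising measures in $V_y$, so its mean squared displacement over $y+B_L$ is at least $W_L(s)$.

Now let $R\to\infty$. By finite speed of propagation, the dynamics over $B_R$ and near the plane agrees with the infinite-volume one up to an error $o(1)$ at each site. Apply the reverse Fatou lemma to the bounded sums over $|\zeta_P|\le L^{1/4}$, and then use $d_{\mu_u}\ge0$. We obtain $\frac1t\int_0^tV(u)\,du\ge W_L(s)-C_L''t^{-1/2}$. Let $t\to\infty$ and then $L\to\infty$.
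\end{proof}

\subsection{Outline of paper}

Section~\ref{sec:slab} records the one input we need about the pure phases, and defines the slab model. Section~\ref{sec:slab-fluct} is the core of the paper and shows that the slab model broadens at each scale. Section~\ref{sec:comparison} compares an arbitrary boundary condition with the slab model, and Section~\ref{sec:conclusion} proves~\eqref{eq:main}.

\section{Pure phases and the slab model}\label{sec:slab}

Throughout, $\beta>\beta_c$ is fixed and $L$ is large. The constants $c,C$ depend only on $\beta$ and may change from line to line. We use the FKG inequality and the resulting monotonicity in fields and boundary conditions freely; see~\cite{FV}.

\subsection{The pure phases}

Duminil-Copin, Goswami and Raoufi~\cite{DGR} proved that for every $\beta>\beta_c$,
\begin{equation}\label{eq:DGR}
 0\le\Cov_{\pi^+}(\sigma_u,\sigma_v)\le Ce^{-c|u-v|}\,.
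\end{equation}
By the GHS inequality~\cite{GHS}, the same bound holds after adding nonnegative fields or pinning any set of spins to plus.

\begin{lemma}\label{lem:pure}
Consider an Ising measure on a finite set $D$, with any boundary condition (free on part of the boundary is allowed), and with external fields bounded by $f$ in absolute value. For every $v\in D$, the mean of $\sigma_v$ is at most
\[
 m+Cf+Ce^{-c\dist(v,D^c)}
\]
in absolute value.
\end{lemma}

\begin{proof}
By monotonicity and spin-flip symmetry, it suffices to treat the plus boundary condition with constant field $f$. Starting from $\pi^+$, pin the sites $u$ of the outer boundary of $D$ to plus one at a time. Each is plus with probability at least $1/2$, so pinning it raises the mean of $\sigma_v$ by at most the current covariance of $\sigma_u$ and $\sigma_v$. By~\eqref{eq:DGR} these increments sum to at most $Ce^{-c\dist(v,D^c)}$. Then turn on the field. The derivative of the mean is $\sum_u\Cov(\sigma_u,\sigma_v)\le C$.
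\end{proof}

\subsection{The slab model}

Write $B=B_L$ and set
\begin{equation}\label{eq:parameters}
 T=\lfloor L^{1/4}/4\rfloor\,,\qquad \ell=(\log L)^{3/4}\,,\qquad g_-=T^{-3/2}\,,\qquad g_+=T^{-5/4}\,.
\end{equation}
The slab has thickness $2T$, and the strength $g$ of gravity is at most $g_+$. Note that $g_+\ell T\le1$. To keep the field from affecting the bulk, we let it saturate at height $\ell$, using the profile $\psi(t)=\ell\tanh(t/\ell)$. Uniformly in $t\in\R$ and $|u|\le1$,
\begin{equation}\label{eq:psi}
\begin{gathered}
 |\psi(t)|\le\min\{|t|,\ell\}\,,\qquad \psi''=-2\ell^{-2}\psi\,\psi'\,,\qquad \tfrac12\psi'(t)\le\psi'(t+u)\le1\,,\\
 \sum_{z\in\Z}\psi'(z+t)\le3\ell\,,\qquad \int|\psi''|=2\,,\qquad \sum_{z\in\Z}|\psi''(z+t)|=2+o(1)\,.
\end{gathered}
\end{equation}

For $a\in\R^B$, let $D(a)=\{(x,z):x\in B,\ a_x-T<z\le a_x+T\}$. Let $\Omega(a)$ be the finite set of configurations on $B\times\Z$ that are plus above $D(a)$ and minus below it. For $w\in\R^B$, give $\sigma\in\Omega(a)$ the weight
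\begin{equation}\label{eq:weight}
 \exp\Big(\beta\sum_{u\sim v}(\sigma_u\sigma_v-1)+g\sum_{v=(x,z)}\big[\psi(z-w_x)\sigma_v-\ell^{-1}\psi(z-w_x)^2\big]\Big)\,.
\end{equation}
Both sums run over the cylinder $B\times\Z$, so the lateral boundary is free. The term $\ell^{-1}\psi^2$ does not depend on $\sigma$, and serves only to make the second sum converge. Let $F(w,a)$ be the logarithm of the total weight. Vertical translation gives
\begin{equation}\label{eq:periodic}
 F(w+\mathbf 1,a+\mathbf 1)=F(w,a)\,.
\end{equation}

\begin{definition}\label{def:slab}
For $s\in[-1,1]^2$, $r\in[0,1]$ and $\alpha\in[0,T/2]$, the \emph{slab model} $\mathbf P_g$ is the probability measure proportional to~\eqref{eq:weight} with
\[
 w_x=s\cdot x+r\,,\qquad a_x=w_x+\alpha\,.
\]
We write $\bE_g,\Var_g,\Cov_g$ for its moments, $D=D(a)$, and $t_v=z-w_x$. The brackets $\av{\cdot}$ denote the average over $(r,\alpha)$ uniform in $[0,1]\times[0,T/2]$, with $s$ fixed.
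\end{definition}

We will use the observables
\[
 N_x=\sum_{z\in\Z}\psi'(t_{(x,z)})\,\sigma_{(x,z)}\,,\qquad N_S=\sum_{x\in S}N_x\,,\qquad N=N_B\,,\qquad Q=\sum_{v\in D}\psi(t_v)\,\sigma_v\,.
\]
In the language of Section~\ref{sec:sketch}, $N_x\approx-2m\phi(x)$. Each $N_x$ is increasing, so all of their covariances are nonnegative. None of these observables depends on $g$, and for any observable $f$ that does not,
\begin{equation}\label{eq:g-derivative}
 \partial_g\bE_g[f]=\Cov_g(f,Q)\,.
\end{equation}

\section{Fluctuations of the slab model}\label{sec:slab-fluct}

We track two quantities,
\[
 J(g,s)=\frac1{|B|}\av{-\sum_v\psi''(t_v)\,\bE_g[\sigma_v]}\,,\qquad
 \kappa(g,s)=\frac{g^2}{|B|}\av{\sum_{x,y\in B}|x-y|^2\Cov_g(N_x,N_y)}\,.
\]
The first measures the jump of the magnetization across the plane. It is close to $2m$ if the interface is much narrower than $\ell$, and by~\eqref{eq:psi} it is always at most $3$. The second plays the role of the stiffness. The goal of this section is the following.

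\begin{proposition}\label{prop:one-scale}
For every $\kappa_0$ there exist $\rho>1$ and $\delta>0$ such that the following holds for all large $L$. If $g\in[g_-,g_+/\rho]$ and $s\in[-1,1]^2$ satisfy $J(g,s)\ge3m/2$ and $\kappa(g,s)\le\kappa_0$, then
\[
 \av{\bE_{\rho g}[Q]-\bE_g[Q]}\ge\delta|B|\,.
\]
\end{proposition}

\subsection{Two consequences of vertical translation}

\begin{lemma}\label{lem:ward}
For all $s\in[-1,1]^2$ and $0<g\le g_+$,
\[
 \Big|\frac g{|B|}\av{\Var_g(N)}-J(g,s)\Big|\le\frac{12\,\ell}T\,.
\]
In particular, $\av{\Var_g(N)}\le4|B|/g$.
\end{lemma}

\begin{proof}
Let $\mathcal N(r,b)$ be the mean of $N$ when $w_x=s\cdot x+r$ and $a_x=s\cdot x+b$. Both the observable and the measure depend on $r$, and differentiating gives
\[
 \partial_1\mathcal N=-\sum_v\psi''(t_v)\,\bE_g[\sigma_v]-g\Var_g(N)\,.
\]
Since $\mathcal N(r+1,b+1)=\mathcal N(r,b)$, the function $r\mapsto\partial_1\mathcal N(r,r+\alpha)$ has period one. Therefore
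\[
 \int_0^{T/2}\!\!\int_0^1\partial_1\mathcal N(r,r+\alpha)\,dr\,d\alpha
 =\int_0^1\!\!\int_0^{T/2}\partial_1\mathcal N(b-\alpha,b)\,d\alpha\,db
 =\int_0^1\big[\mathcal N(b,b)-\mathcal N(b-\tfrac T2,b)\big]\,db\,.
\]
By~\eqref{eq:psi} we have $|\mathcal N|\le3\ell|B|$. Dividing by $|B|T/2$ proves the lemma.
\end{proof}

The next lemma says that block averages have exponential tails on the scale of one lattice unit. It holds for every value of the parameters.

\begin{lemma}\label{lem:tails}
For every $S\subset B$ and every $|\lambda|\le g/2$,
\[
 \log\bE_g\big[e^{\lambda(N_S-\bE_g[N_S])}\big]\le2|\lambda|\,|S|\,.
\]
\end{lemma}

\begin{proof}
Let $0\le\lambda\le g/2$, and let $\bE^\lambda$ denote expectation after tilting by $e^{\lambda N_S}$. By~\eqref{eq:psi}, the tilted field at $v$ is at most
\[
 g\psi(t_v)+\lambda\psi'(t_v)\le g\psi(t_v+1)\,.
\]
The tilted measure is thus stochastically dominated by the model with parameters $(w-\mathbf 1,a-\mathbf 1)$, which is $\mathbf P_g$ shifted down by one. Summing by parts in each column,
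\begin{align*}
 \bE^\lambda[N_S]-\bE_g[N_S]
 &\le\sum_{x\in S}\sum_z\psi'(z-w_x)\,\bE_g[\sigma_{(x,z+1)}-\sigma_{(x,z)}]\\
 &\le\sum_{x\in S}\sum_z\big|\psi'(z-1-w_x)-\psi'(z-w_x)\big|\le2|S|\,.
\end{align*}
The left side is the derivative in $\lambda$ of the quantity to be bounded, so we conclude by integrating. For $\lambda<0$, shift up instead.
\end{proof}

\subsection{The stiffness is bounded for most slopes}

\begin{lemma}\label{lem:stiffness}
There is a constant $C_0=C_0(\beta)$ such that, for all $0<g\le g_+$,
\[
 \int_{[-1,1]^2}\kappa(g,s)\,ds\le C_0\,.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: $F$ is supermodular.} Let $\sigma\in\Omega(a)$ and $\sigma'\in\Omega(a')$. Then $\sigma\wedge\sigma'\in\Omega(a\vee a')$ and $\sigma\vee\sigma'\in\Omega(a\wedge a')$. Replacing the pair $(\sigma,\sigma')$ by $(\sigma\wedge\sigma',\sigma\vee\sigma')$ does not decrease the sum of the two interaction terms. The field $g\psi(z-w_x)$ is decreasing in $w_x$. So if we also replace $(w,w')$ by $(w\vee w',w\wedge w')$, the larger spin at each site is paired with the larger field, and the sum of the field terms does not decrease either. The four functions theorem~\cite{AD} now gives
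\[
 F(w,a)+F(w',a')\le F(w\vee w',a\vee a')+F(w\wedge w',a\wedge a')\,.
\]

\smallskip\noindent
\emph{Step 2: its average over shifts is concave.} The function $F$ is smooth in $w$ but not in $a$. Let $F_\gamma$ be its convolution, in the variable $a$ only, with a smooth probability density supported in $[-\gamma,\gamma]^B$, where $0<\gamma<1$. Put
\[
 G_\gamma(w,a)=\int_0^1F_\gamma(w+r\mathbf 1,a+r\mathbf 1)\,dr\,.
\]
This function is smooth and supermodular, so the off-diagonal entries of its Hessian $(G_{ij})$ are nonnegative. By~\eqref{eq:periodic} it is unchanged when the same real number is added to all $2|B|$ coordinates, so the rows of the Hessian sum to zero. In any direction $u$, therefore,
\begin{equation}\label{eq:laplacian}
 -\partial_u^2G_\gamma=\frac12\sum_{i\ne j}G_{ij}\,(u_i-u_j)^2\,,
\end{equation}
and every term is nonnegative.

Fix $\alpha$, and let $\Phi_\gamma(s)$ be the value of $G_\gamma$ at $w_x=s\cdot x$ and $a_x=s\cdot x+\alpha$. Keep in~\eqref{eq:laplacian} only the pairs of $w$-coordinates. We find that $\Phi_\gamma$ is concave, and that for $k=1,2$,
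\begin{equation}\label{eq:concavity}
 -\partial_{s_k}^2\Phi_\gamma(s)\ge\frac12\sum_{x\ne y}(x_k-y_k)^2\,\partial_{w_x}\partial_{w_y}G_\gamma\,.
\end{equation}

\smallskip\noindent
\emph{Step 3: its oscillation is $O(|B|)$.} Let $s\in[-2,2]^2$, and let $w,a$ be any of the parameters at which $F$ is evaluated in $\Phi_\gamma(s)$. The field term in~\eqref{eq:weight} is at most $Cg\ell T|B|\le C|B|$ in absolute value. The set $D(a)$ has $2T|B|$ sites and at most $C|B|$ boundary edges, and its translates tile $\Z^3$. Let $p$ be the zero-field pressure for the interaction in~\eqref{eq:weight}. Cutting a large box into such tiles shows that the zero-field log-partition function of $D(a)$ is within $C|B|$ of $2T|B|p$. Hence $|\Phi_\gamma(s)-2T|B|p|\le C|B|$ on $[-2,2]^2$.

By concavity, $|\partial_{s_k}\Phi_\gamma|\le C|B|$ on $[-1,1]^2$. So the integral of the left side of~\eqref{eq:concavity} over $[-1,1]^2$ is at most $C|B|$.

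\smallskip
It remains to let $\gamma\to0$. For $x\ne y$ we have $\partial_{w_x}\partial_{w_y}F=g^2\Cov_g(N_x,N_y)$. For fixed $s$ and $\alpha$, and all but finitely many $r\in[0,1]$, no coordinate of $a$ is an integer, and then $F_\gamma=F$ near $(w,a)$ for small $\gamma$. Fatou's lemma gives
\[
 \int_{[-1,1]^2}\int_0^1g^2\sum_{x,y}(x_k-y_k)^2\Cov_g(N_x,N_y)\,dr\,ds\le C|B|\,.
\]
Sum over $k$ and average over $\alpha$.
\end{proof}

\subsection{Broadening at one scale}

\begin{proof}[Proof of Proposition~\ref{prop:one-scale}]
Set $K=\max\{2,(32\kappa_0/m)^{1/2}\}$ and $R=\lceil Kg^{-1/2}\rceil$. Then $K^2\le gR^2\le4K^2$, and $R\le L$ for large $L$. In this proof $c$ and $C$ do not depend on $K$.

\smallskip\noindent
\emph{Step 1: blocks of side $R$ fluctuate.} Partition $B$ into blocks using a square grid of mesh $R$ with a uniformly random offset. Two columns within distance $R/4$ share a block with probability at least $1/2$. Since covariances are nonnegative, the mean of $\sum_S\Var_g(N_S)$ over the grid is at least
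\[
 \frac12\sum_{|x-y|\le R/4}\Cov_g(N_x,N_y)\ge\frac12\Big(\Var_g(N)-\frac{16}{R^2}\sum_{x,y}|x-y|^2\Cov_g(N_x,N_y)\Big)\,.
\]
By Lemma~\ref{lem:ward} and the hypothesis on $J$, we have $\av{\Var_g(N)}\ge m|B|/g$. We can therefore fix a partition, into at most $C|B|/R^2$ blocks $S$, for which
\begin{equation}\label{eq:block-variance}
 \sum_S\av{\Var_g(N_S)}\ge\frac{|B|}{2g}\Big(m-\frac{16\kappa_0}{K^2}\Big)\ge\frac{m|B|}{4g}\,.
\end{equation}

Let $X_S=(N_S-\bE_g[N_S])/R^2$. Lemma~\ref{lem:tails} with $\lambda=\pm R^{-2}$ gives $\bE_g[e^{|X_S|}]\le2e^2$. Together with~\eqref{eq:block-variance}, this yields
\[
 \sum_S\av{\bE_g[X_S^2]}\ge\frac c{K^2}\,\frac{|B|}{R^2}\,,\qquad \sum_S\av{\bE_g[X_S^4]}\le C\,\frac{|B|}{R^2}\,.
\]
H\"older's inequality bounds a second moment by the first moment to the power $2/3$ times the fourth moment to the power $1/3$. Hence
\begin{equation}\label{eq:first-moment}
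 \sum_S\av{\bE_g|N_S-\bE_g[N_S]|}\ge cK^{-3}|B|\,.
\end{equation}

\smallskip\noindent
\emph{Step 2: stronger gravity suppresses these fluctuations.} Keep the partition fixed. For $t\in[g,g_+]$, let $\sigma,\sigma'$ be independent samples of $\mathbf P_t$, use primes for observables of $\sigma'$, and define
\[
 Y=\sum_S|N_S-N_S'|\,,\qquad A(t)=\av{\bE_t^{\otimes2}[Y]}\,.
\]
Jensen's inequality and~\eqref{eq:first-moment} give $A(g)\ge cK^{-3}|B|$. On the other hand, $\sum_S\Var_t(N_S)\le\Var_t(N)$. So by Cauchy--Schwarz and Lemma~\ref{lem:ward},
\[
 A(t)\le\Big(\frac{C|B|}{R^2}\av{\Var_t(N)}\Big)^{1/2}\le\frac{C|B|}K\sqrt{g/t}\,.
\]
Taking $\rho$ to be a large enough constant times $K^4$, we get
\begin{equation}\label{eq:drop}
 A(g)-A(\rho g)\ge cK^{-3}|B|\,.
\end{equation}

\smallskip\noindent
\emph{Step 3: the measure must move.} The functions $N-N'+Y$ and $N-N'-Y$ are both increasing in $\sigma$ and decreasing in $\sigma'$. The FKG inequality for the pair $(\sigma,-\sigma')$ shows that their covariance is nonnegative. That is,
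\begin{equation}\label{eq:newman}
 \Var_t^{\otimes2}(Y)\le\Var_t^{\otimes2}(N-N')=2\Var_t(N)\,.
\end{equation}
By~\eqref{eq:g-derivative}, $A'(t)=\av{\Cov_t^{\otimes2}(Y,Q+Q')}$. Cauchy--Schwarz and~\eqref{eq:newman} give
\[
 |A'(t)|\le2\av{\Var_t(N)}^{1/2}\av{\Var_t(Q)}^{1/2}\,.
\]
Integrate over $[g,\rho g]$, and apply Cauchy--Schwarz and Lemma~\ref{lem:ward} once more. With~\eqref{eq:drop}, we obtain
\[
 cK^{-3}|B|\le2\big(4|B|\log\rho\big)^{1/2}\Big(\int_g^{\rho g}\av{\Var_t(Q)}\,dt\Big)^{1/2}\,.
\]
By~\eqref{eq:g-derivative}, the last integral equals $\av{\bE_{\rho g}[Q]-\bE_g[Q]}$. This proves the proposition with $\delta=c/(K^6\log\rho)$.
\end{proof}

\section{From an arbitrary boundary condition to the slab}\label{sec:comparison}

Fix a plane $P(x)=s\cdot x+r_0$ with $s\in[-1,1]^2$. After a vertical translation we may assume $r_0\in[0,1)$. Fix a boundary condition $\eta$, and let
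\[
 \Lambda=\Lambda_L(P)\,,\qquad \mu=\pi_\Lambda^\eta\,,\qquad W=\max\{W_L(\mu,P),0\}\,.
\]
In this section we assume that $W\le\log L$, and show that the slab model of slope $s$ is then narrow too. All bounds are uniform in $(r,\alpha)$. Put
\[
 Q_*=m\sum_{v\in D}|\psi(t_v)|\,,
\]
which is the mean of $Q$ for a perfectly flat interface between the pure phases. We write $H(\cdot\mid\cdot)$ for relative entropy.

\begin{lemma}\label{lem:trial}
There is a probability measure $\nu$ on $\{\pm1\}^D$ such that
\[
 H(\nu\mid\mathbf P_0)\le C\Big(\frac{\log L}{T^2}+\frac TL\Big)|B|\qquad\text{and}\qquad \nu(Q)\ge Q_*-C(W+1)|B|\,.
\]
\end{lemma}

\begin{proof}
We insert the top and bottom of the slab into $\mu$, and disturb $\mu$ only near them. For real $j$, call $\{(x,z):x\in B,\ j<z-s\cdot x\le j+1\}$ the \emph{layer} at height $j$. The quantity $z-s\cdot x$ changes by at most one along an edge, so each layer separates the cylinder $B\times\Z$.

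Let $K^+$ and $K^-$ be the layers immediately above and below $D$. Their heights lie in $[T,3T/2+1]$ and $[-T-1,-T/2]$ respectively. Let $\mathcal K^+$ be the event that $K^+$ is all plus, let $\mathcal K^-$ be the event that $K^-$ is all minus, and let $\mathcal K=\mathcal K^+\cap\mathcal K^-$.

Each of the four ranges $\pm[T/8,T/4]$ and $\pm[2T,3T]$ contains at least $cT$ disjoint layers, all at distance at least $cT$ from the plane. By the definition of $W$ and~\eqref{eq:deficit-positive}, we can choose one layer $S$ in each range such that
\begin{equation}\label{eq:good-layer}
 \sum_{v\in S}d_\mu(v)\le\frac{C\log L}{T^2}|B|\,.
\end{equation}
Let $U^+$ be the part of $B\times\Z$ strictly between the two upper layers, and $U^-$ the part strictly between the two lower ones. Then $K^\pm\subset U^\pm$, and the chosen layers are at distance at least $cT$ from $K^\pm$. The outer boundary of $U^\pm$ consists of sites of the chosen layers and at most $CLT$ lateral sites.

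Given the spins outside $U^+\cup U^-$, the two regions are independent under $\mu$. Let $e^{f^\pm}$ be the conditional probability of $\mathcal K^\pm$. Then $f^\pm$ is a function of the spins on the outer boundary of $U^\pm$, and it changes by at most $C$ when one of them is flipped.

Define $\widetilde\nu$ by sampling the spins outside $U^+\cup U^-$ from $\mu$, and then sampling the spins inside from their conditional law given $\mathcal K$. Its density with respect to $\mu$ is $\mathbf 1_{\mathcal K}\,e^{-f^+-f^-}$. Since $\mathcal K^+$ is increasing and $\mathcal K^-$ is decreasing, the FKG inequality gives
\begin{equation}\label{eq:entropy-split}
 H\big(\widetilde\nu\mid\mu(\cdot\mid\mathcal K)\big)=\log\mu(\mathcal K)-\mu(f^++f^-)\le\sum_\pm\big[\log\mu(\mathcal K^\pm)-\mu(f^\pm)\big]\,.
\end{equation}
Consider the plus term, and let $\widehat\mu=\pi_\Lambda^+(\cdot\mid\mathcal K^+)$. By monotonicity, and then Jensen's inequality for $u\mapsto u\log u$,
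\[
 \log\mu(\mathcal K^+)\le\log\pi_\Lambda^+\big(e^{f^+}\big)\le\frac{\pi_\Lambda^+(f^+e^{f^+})}{\pi_\Lambda^+(e^{f^+})}=\widehat\mu(f^+)\,.
\]
The measure $\widehat\mu$ stochastically dominates $\mu$, and a monotone coupling gives
\[
 \widehat\mu(f^+)-\mu(f^+)\le C\sum_{v\in\partial U^+}\big[\widehat\mu(\sigma_v)-\mu(\sigma_v)\big]\,.
\]
The lateral sites contribute at most $CLT$. On the two chosen layers, Lemma~\ref{lem:pure} applied to $\Lambda\setminus K^+$ bounds each summand by $d_\mu(v)+Ce^{-cT}$. The minus term is symmetric. By~\eqref{eq:good-layer}, the right side of~\eqref{eq:entropy-split} is at most $C(T^{-2}\log L+T/L)|B|$.

Let $\nu$ be the marginal of $\widetilde\nu$ on $D$. The marginal of $\mu(\cdot\mid\mathcal K)$ on $D$ is a mixture of Ising measures that differ from $\mathbf P_0$ only in their lateral boundary conditions. Its density with respect to $\mathbf P_0$ is therefore at most $e^{CLT}$. Taking marginals does not increase relative entropy, so the first claim follows.

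For the second claim, conditioning on $\mathcal K^+$ raises the spins of $U^+$, and conditioning on $\mathcal K^-$ lowers those of $U^-$. Hence $\psi(t_v)\,\nu(\sigma_v)\ge\psi(t_v)\,\mu(\sigma_v)$ for all $v\in D$. Now $|t_v-\zeta_P(v)|\le1$. Apart from $O(1)$ sites in each column, $t_v$ thus has the sign of $\zeta_P(v)$, and $|\psi(t_v)|\le2|\zeta_P(v)|$. Using~\eqref{eq:deficit-positive} again, we get $\mu(Q)\ge Q_*-C(W+1)|B|$.
\end{proof}

\begin{proposition}\label{prop:narrow}
Suppose $W\le\log L$. For all $g\in[g_-,g_+]$,
\begin{equation}\label{eq:Q-bounds}
 Q_*-C(W+1)|B|\le\bE_g[Q]\le Q_*+C\ell|B|\,,
\end{equation}
and $J(g,s)\ge3m/2$.
\end{proposition}

\begin{proof}
By convexity of $g\mapsto\log\bE_0[e^{gQ}]$ and the Gibbs variational principle,
\[
 g\,\bE_g[Q]\ge\log\bE_0\big[e^{gQ}\big]\ge g\,\nu(Q)-H(\nu\mid\mathbf P_0)\,.
\]
By Lemma~\ref{lem:trial} and~\eqref{eq:parameters}, $H(\nu\mid\mathbf P_0)/g_-=o(|B|)$. This gives the lower bound in~\eqref{eq:Q-bounds}.

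For $v\in D$, Lemma~\ref{lem:pure} gives $|\bE_g[\sigma_v]|\le\bar m_v$, where $\bar m_v=m+Cg\ell+Ce^{-c\dist(v,D^c)}$. We have
\begin{equation}\label{eq:bulk-error}
 \sum_{v\in D}|\psi(t_v)|\,(\bar m_v-m)\le C\ell\,\big(g\ell T|B|+|B|+LT\big)\le C\ell|B|\,,
\end{equation}
which gives the upper bound.

Next let $e_v=\bar m_v-\sgn(t_v)\,\bE_g[\sigma_v]$, which is nonnegative. By~\eqref{eq:bulk-error} and the lower bound in~\eqref{eq:Q-bounds},
\[
 \sum_{v\in D}|\psi(t_v)|\,e_v\le C(W+\ell)|B|\le C|B|\log L\,.
\]
By~\eqref{eq:psi}, $-\psi''(t)=\sgn(t)\,|\psi''(t)|$ and $|\psi''|\le2\ell^{-2}|\psi|$. The frozen spins outside $D$ have the sign of $t_v$. Therefore
\[
 -\sum_v\psi''(t_v)\,\bE_g[\sigma_v]\ge m\sum_{v\in B\times\Z}|\psi''(t_v)|-\frac2{\ell^2}\sum_{v\in D}|\psi(t_v)|\,e_v\ge\Big(2m-o(1)-\frac{C\log L}{\ell^2}\Big)|B|\,.
\]
Since $\ell^2=(\log L)^{3/2}$, this is at least $\frac32m|B|$ for large $L$.
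\end{proof}

\section{Roughness at generic slopes}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{sec:deductions}, it remains to prove~\eqref{eq:main}. Given $\eps$, put $\kappa_0=2C_0/\eps$, with $C_0$ as in Lemma~\ref{lem:stiffness}. Let $\rho$ and $\delta$ be given by Proposition~\ref{prop:one-scale}. Define the scales
\[
 g_j=\rho^jg_-\,,\qquad 0\le j\le n\,,\qquad\text{where}\qquad n=\Big\lfloor\frac{\log(g_+/g_-)}{\log\rho}\Big\rfloor\ge\frac{\log L}{20\log\rho}
\]
for large $L$. Let $E_L$ be the set of slopes $s\in[-1,1]^2$ for which $\kappa(g_j,s)>\kappa_0$ for more than half of the indices $0\le j<n$. By Lemma~\ref{lem:stiffness} and Markov's inequality, $E_L$ has measure at most $2C_0/\kappa_0=\eps$.

Take $s\notin E_L$, a plane $P$ of slope $s$, and any boundary condition $\eta$. Define $W$ as in Section~\ref{sec:comparison}. If $W>\log L$ there is nothing to prove. Otherwise Proposition~\ref{prop:narrow} gives $J(g_j,s)\ge3m/2$ for every $j$, so Proposition~\ref{prop:one-scale} applies to at least $n/2$ indices. By~\eqref{eq:g-derivative}, $\bE_g[Q]$ is nondecreasing in $g$, so the other indices contribute nonnegative increments. Summing over $j$ and using~\eqref{eq:Q-bounds},
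\[
 \frac{\delta n}2\,|B|\le\av{\bE_{g_n}[Q]-\bE_{g_0}[Q]}\le C(W+\ell)|B|\,.
\]
Since $\ell=o(\log L)$, we conclude that $W\ge c\log L$ for all large $L$, where $c>0$ depends only on $\beta$ and $\eps$. Taking the infimum over $P$ and $\eta$ proves~\eqref{eq:main}.
\end{proof}

\end{document}
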